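\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\SV}[1]{\left\lVert#1\right\rVert}
\newcommand*{\mir}[1]{\overline{#1}}

\title{Haken four-manifolds with vanishing Euler characteristic and their simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed Haken $4$-manifold has zero Euler characteristic if and only if it is a graph manifold: it splits, along aspherical $\pi_1$-injective hypersurfaces with virtually solvable fundamental group, into pieces that are Seifert fibered by circles or by flat surfaces. In particular, its simplicial volume vanishes. Thus the converse of Gromov's question on simplicial volume and Euler characteristic has a positive answer for all Haken $4$-manifolds, a class that contains the Davis manifolds for which Milizia raised it. We also deduce that Haken $4$-manifolds with hyperbolic fundamental group have strictly positive Euler characteristic, and that those with zero Euler characteristic are determined by their fundamental groups. The main step is a theorem on gluing mirrors of graph orbifolds, which reduces the problem to flag triangulations of the $3$-sphere.
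\end{abstract}

\section{Introduction}

Gromov asked whether a closed aspherical manifold with zero simplicial volume must have zero Euler characteristic \cite[p.~232]{Gro93}. The converse is true for surfaces. It is false in odd dimensions $\ge 3$ and in even dimensions $\ge 6$, because of odd-dimensional hyperbolic manifolds and their products. This paper is about the remaining dimension.

\begin{question}[{see \cite[Question 8.1]{Mil}}]\label{q:main}
Let $M$ be a closed aspherical $4$-manifold with $\chi(M)=0$. Does the simplicial volume $\SV{M}$ vanish?
\end{question}

Milizia asks this both in general and for the manifolds $M(T)$ that Davis' construction associates with flag triangulations $T$ of $S^3$. Behind it lies a structural problem. The Euler characteristic of a closed aspherical $4$-manifold is expected to be nonnegative, and one would like to know which manifolds attain the value zero.

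The answer to Question \ref{q:main} is positive for mapping tori of $3$-manifolds, by a theorem of Bucher and Neofytidis \cite{BN}. Nonpositively curved Riemannian $4$-manifolds with $\chi=0$ were studied by Connell, Ruan and Wang \cite{CRW}, and their simplicial volume has recently been shown to vanish \cite{NPC}. In the direction asked by Gromov, Kim and Wan \cite{KW} proved that a nonpositively curved $4$-manifold with $\chi\neq 0$ has positive simplicial volume. Lai and Wan \cite{LW} did the same for a class of Davis manifolds that includes Milizia's example $M(T_{12})$.

We consider \emph{Haken} $4$-manifolds, introduced by Foozwell and Rubinstein \cite{FR11}. As in dimension three, these are manifolds that can be reduced to balls by a finite sequence of cuts along essential hypersurfaces. The class contains Davis' manifolds and, more generally, nonpositively curved cubical manifolds with embedded two-sided hyperplanes. It also contains aspherical surface bundles over surfaces, and mapping tori of and circle bundles over Haken $3$-manifolds. The gluing maps are arbitrary, so a Haken manifold need not have a locally CAT(0) metric. Edmonds \cite{Edm} proved that $\chi\ge 0$ for Haken $4$-manifolds; see also Davis and Edmonds \cite{DE}. We determine when equality holds. All our $4$-manifolds are smooth and orientable.

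\subsection{The structure theorem}

\begin{definition}\label{def:intro}
A closed aspherical $4$-manifold is a \emph{graph manifold} if it can be cut, along finitely many disjoint aspherical $\pi_1$-injective hypersurfaces with virtually solvable fundamental group, into pieces that are Seifert fibered by $\pi_1$-injective circles or by $\pi_1$-injective flat surfaces.
\end{definition}

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:main_intro}
A closed Haken $4$-manifold $M$ has $\chi(M)=0$ if and only if it is a graph manifold.
\end{theorem}

This can be read as a geometrization theorem. By geometrizing the bases, one can arrange that the pieces fibered by circles lie over finite-volume hyperbolic or flat $3$-orbifolds. The decomposition exists in $M$ itself, with its given smooth structure, and no finite cover is needed.

\begin{corollary}\label{cor:sv}
If a closed Haken $4$-manifold $M$ has $\chi(M)=0$, then $\SV{M}=0$.
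\end{corollary}

In particular, Question \ref{q:main} has a positive answer for Davis' manifolds. That special case can also be approached through virtual fibering \cite{Kie,HK,BN}, but this route relies on residual properties that the fundamental group of a Haken manifold may lack. We do not settle Question \ref{q:main} for arbitrary aspherical manifolds.

Theorem \ref{thm:main_intro} also gives the strict form of Hopf's sign conjecture in this class.

\begin{corollary}\label{cor:hopf}
Let $M$ be a closed Haken $4$-manifold. If $\pi_1(M)$ has no subgroup isomorphic to $\Z^2$, for instance if it is hyperbolic, then $\chi(M)>0$.
\end{corollary}

Finally, it leads to an analogue of Waldhausen's rigidity theorem.

\begin{theorem}[Theorem \ref{thm:rigid}]\label{thm:rigid_intro}
Let $M$ and $M'$ be closed Haken $4$-manifolds with zero Euler characteristic, whose fundamental groups are not virtually solvable. Every homotopy equivalence $M\to M'$ is homotopic to a diffeomorphism.
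\end{theorem}

Topological rigidity is already known in the virtually solvable case \cite[\S 11.5]{FQ}. Hence the conjecture that homotopy equivalences between closed Haken manifolds are homotopic to homeomorphisms \cite[Conjecture 1]{Edm} holds in dimension four when $\chi=0$.

\subsection{Gluing mirrors}

Following \cite{DE}, after each cut we declare the new boundary to be a mirror. This produces a closed orbifold with the same Euler characteristic. At the end we are left with the Coxeter orbifolds of some flag triangulations of $S^3$. These have $\chi\geq 0$ by a theorem of Davis and Okun \cite{DO}. The triangulations with $\chi=0$ are described by a conjecture of Lutz and Nevo \cite{LN}, proved in a recent preprint of Choi \cite{Choi}, which we use. Our contribution is the way back, from the final pieces to the manifold.

\begin{theorem}[Theorem \ref{thm:glue}]
Let $O$ be a closed right-angled $4$-orbifold, and let $O|N$ be obtained by cutting $O$ along a hypersurface $N$ and turning both copies of $N$ into mirrors. If $O|N$ is a graph orbifold, then so is $O$.
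\end{theorem}

The same statement in dimension three is false: cutting a fibered hyperbolic $3$-manifold along a fiber gives a product. In dimension four the mirrors are three-dimensional, and so they have a canonical decomposition that every gluing map respects up to isotopy. We show that a graph structure can be modified until it induces exactly that decomposition on the mirrors. The fibrations then match along the Seifert pieces. Along the hyperbolic pieces one finds interval bundles, whose fibers close up because of Mostow rigidity.

\subsection*{Structure of the paper}

Section \ref{sec:pre} fixes the terminology and states the three-dimensional results that we need. Section \ref{sec:haken} introduces Haken and graph orbifolds. In Section \ref{sec:glue} we prove the gluing theorem. In Section \ref{sec:main} we deduce Theorem \ref{thm:main_intro} and its corollaries. Section \ref{sec:rigid} deals with rigidity, and Section \ref{sec:questions} collects some open questions.

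\section{Preliminaries}\label{sec:pre}

\subsection{Simplicial volume}

The simplicial volume $\SV{M}$ of a closed oriented $n$-manifold is the infimum of the $\ell^1$-norms of the real singular cycles representing its fundamental class. We only need Gromov's vanishing theorem \cite[\S 3.1]{Gro82}. It says that $\SV{M}=0$ if $M$ has a cover of multiplicity at most $n$ by connected open sets whose fundamental groups have amenable image in $\pi_1(M)$.

\subsection{Orbifolds and fibrations}

Orbifolds are smooth, effective and, except for universal covers, compact. They may have boundary, which is not to be confused with their mirrors. The symbols $\pi_1$ and $\chi$ denote the orbifold fundamental group and Euler characteristic. An orbifold is \emph{aspherical} if the universal cover of each component is a contractible manifold.

A \emph{hypersurface} is a connected, two-sided, properly embedded suborbifold of codimension one. In particular it is transverse to the mirrors. It is \emph{essential} if it is aspherical and $\pi_1$-injective. Cutting an aspherical orbifold along disjoint essential hypersurfaces gives aspherical $\pi_1$-injective pieces. Conversely, gluing aspherical orbifolds along aspherical $\pi_1$-injective boundary components gives an aspherical orbifold in which the pieces are $\pi_1$-injective.

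An orbifold is \emph{right-angled} if it is obtained from an orientable manifold with corners, having embedded faces, by turning some faces into mirrors. Its local groups are powers of $\Z/2$. Fibrations and isotopies are always arranged to be products in collars, so that they can be glued or reflected.

\begin{definition}
Let $d\in\{1,2\}$. A \emph{$d$-fibration} of a connected orbifold $B$ is an orbifold fiber bundle $p\colon B\to Q$, with $\partial B=p^{-1}(\partial Q)$, whose generic fiber is a $\pi_1$-injective closed connected Euclidean $d$-orbifold. The fundamental group of the generic fiber, a normal subgroup of $\pi_1(B)$, is the \emph{fiber group}.
\end{definition}

For $d=1$ the generic fiber is a circle or an interval with two mirrors. If $B$ is aspherical, then so is $Q$, and $p$ lifts to a bundle $\widetilde B\to\widetilde Q$ with fiber $\R^d$. Given a Riemannian metric on $B$, we can uniformize the fibers and normalize their volume. So we always assume that the fibers carry a smoothly varying family of flat metrics.

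There are two ways to change the dimension of the fibers.
\begin{itemize}
\item Composing a $1$-fibration with a $1$-fibration of its base gives a $2$-fibration.
\item The translation lattices of the fibers of a $2$-fibration form a local system of rank two on the base. A \emph{slope} is a primitive local subsystem of rank one. Equivalently, it is the commensurability class of an infinite cyclic subgroup of the fiber group that is normal in $\pi_1(B)$. The geodesics of the fibers in the direction of a slope form a $1$-fibration of $B$.
\end{itemize}

\begin{lemma}\label{lem:flat}
A closed flat $3$-orbifold whose local groups are $2$-groups has a $1$-fibration.
\end{lemma}

\begin{proof}
If the point group preserves a rational line, the lines parallel to it give the fibration. Otherwise the point group is cubic, and it contains a rotation $g$ of order $3$. The translation lattice $\Lambda$ is then primitive, face-centred or body-centred cubic, and in each case it has a basis that $g$ permutes cyclically. Hence $H^2(\langle g\rangle;\Lambda)=0$, so $g$ lifts to an element of order $3$ of the crystallographic group. This element fixes a point, contrary to the assumption.
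\end{proof}

\subsection{Three-dimensional orbifolds}

We say that a connected $3$-orbifold is:
\begin{itemize}
\item \emph{thin}, if it has nonempty boundary and a $2$-fibration;
\item \emph{Seifert}, if it has a $1$-fibration over a base with negative Euler characteristic;
\item \emph{hyperbolic}, if it is a complete finite-volume hyperbolic orbifold with its cusps (if any) truncated.
\end{itemize}
A thin orbifold is either $E\times[-1,1]$, with $E$ closed and Euclidean, or the quotient of such a product by an involution that reverses the interval. Its universal cover is a slab $\R^2\times[-1,1]$, and its fiber group is the group of a boundary component. Seifert and hyperbolic orbifolds will be called \emph{thick}. Their groups contain nonabelian free subgroups. A $1$-fibered $3$-orbifold with nonempty $\pi_1$-injective boundary is Seifert or thin, according to whether its base has $\chi<0$ or $\chi=0$.

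\begin{definition}\label{def:reduced}
A decomposition of a closed aspherical $3$-orbifold along disjoint essential Euclidean hypersurfaces is \emph{alternating} if every piece is thin or thick, and every hypersurface has a thin piece on exactly one side.

A thin piece is \emph{redundant} if all the pieces adjacent to it are Seifert, and it has a slope that agrees with their fibers along each of its boundary components. An alternating decomposition without redundant pieces is \emph{reduced}.
\end{definition}

If we shrink each product piece of a reduced decomposition to a single hypersurface, we obtain the characteristic toric (JSJ) splitting. The next theorem gathers the classical results that we use.

\begin{theorem}\label{thm:3d}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:geo} An aspherical $3$-orbifold whose boundary components, if any, are Euclidean and $\pi_1$-injective can be cut along disjoint essential Euclidean hypersurfaces so that each piece is hyperbolic, $1$-fibered, thin, or closed and flat.
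\item\label{it:jsj} Any two reduced decompositions of a closed aspherical right-angled $3$-orbifold are isotopic.
\item\label{it:fib} On a right-angled $3$-orbifold that is thin or Seifert, two $d$-fibrations with commensurable fiber groups are isotopic. In particular, the $2$-fibration of a thin one and the $1$-fibration of a Seifert one are unique up to isotopy.
\item\label{it:hyp} A diffeomorphism between hyperbolic right-angled $3$-orbifolds, truncated along cusp sections of the same area, is isotopic to an isometry. Their isometry groups are finite.
\end{enumerate}
\end{theorem}

Part \ref{it:geo} is the geometrization of $3$-orbifolds; see \cite{KL}, together with \cite{MS,DL} for the nonorientable case. The other parts come from the work of Waldhausen \cite{Wal}, Johannson \cite{Joh} and Bonahon--Siebenmann \cite{BS85,BS87}, and from Mostow--Prasad rigidity. (The mirrors of a right-angled orbifold form a boundary pattern in the sense of \cite{Joh}.) For closed non-Haken manifolds, the isotopy statements are in \cite{Sco,BO,GMT}.

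\section{Haken orbifolds and graph orbifolds}\label{sec:haken}

Let $T$ be a flag triangulation of $S^3$, with $f_0$ vertices and $f_1$ edges. The Davis manifold $M(T)\subseteq[-1,1]^{V(T)}$ is the union of the faces of the cube whose free coordinates span a simplex of $T$. Its quotient by the coordinate reflections is a closed aspherical right-angled orbifold $P_T$. The underlying space of $P_T$ is a standard $4$-ball, with one mirror for each vertex of $T$; this determines the smooth structure \cite{Dav}. The group $\pi_1(P_T)$ is the right-angled Coxeter group of $T$, and
\[
\chi(P_T)=\sum_{\sigma\in T}\left(-\tfrac12\right)^{|\sigma|}=\frac{\gamma_2(T)}{16},
\qquad \gamma_2(T)=16-5f_0+f_1,
\]
where the sum includes the empty simplex. We use the notation $P_T$ for flag spheres of lower dimension as well. A \emph{square} is a full subcomplex that is a cycle of length four.

\begin{theorem}\label{thm:spheres}
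Let $T$ be a flag triangulation of $S^3$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:do} \textup{(Davis--Okun \cite[Theorem 11.2.1]{DO})} We have $\gamma_2(T)\ge 0$.
\item\label{it:choi} \textup{(Choi \cite[Theorem 1.3]{Choi})} If $\gamma_2(T)=0$, then $T$ can be reduced to the octahedral $3$-sphere by a sequence of edge collapses through flag spheres, in which the link of each collapsed edge is a square.
\end{enumerate}
\end{theorem}

Let $N$ be a hypersurface in a closed right-angled $4$-orbifold $O$. We write $O|N$ for the closed right-angled orbifold obtained by cutting along $N$ and turning the two copies of $N$ into mirrors. Each copy is counted with weight one half, so
\begin{equation}\label{eq:chi}
\chi(O|N)=\chi(O).
\end{equation}

\begin{definition}\label{def:haken}
A closed right-angled $4$-orbifold $O$ is \emph{Haken} if there is a sequence $O=O_0,O_1,\dots,O_m$, with $O_{i+1}=O_i|N_i$ for some hypersurface $N_i$, such that every component of $O_m$ is of the form $P_T$ for a flag triangulation $T$ of $S^3$.
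\end{definition}

The cells at the end of a hierarchy in the sense of Foozwell and Rubinstein are dual to flag spheres \cite{Edm,DE}. So their closed Haken $4$-manifolds satisfy Definition \ref{def:haken}. We will not need the conditions that they impose on the intermediate steps.

\begin{definition}\label{def:graph}
A \emph{graph structure} on a closed aspherical $4$-orbifold consists of:
\begin{itemize}
\item a finite, possibly empty, family of disjoint essential hypersurfaces with virtually solvable fundamental groups, called \emph{seams};
\item a $1$-fibration or a $2$-fibration on each of the pieces obtained by cutting along the seams. These pieces are called \emph{blocks}.
\end{itemize}
A \emph{graph orbifold} is a closed aspherical $4$-orbifold, possibly disconnected, that has a graph structure.
\end{definition}

The fibrations on the two sides of a seam are not required to be related. For manifolds, this is the precise form of Definition \ref{def:intro}. Blocks and seams have zero Euler characteristic, hence so do graph orbifolds.

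\begin{remark}\label{rmk:refine}
The base of a $1$-fibered block satisfies the hypothesis of Theorem \ref{thm:3d}\ref{it:geo}. The preimages of the hypersurfaces given by that theorem are essential and have virtually solvable groups, so they can be added to the seams. We call this \emph{geometrizing} the block.
\end{remark}

\section{Gluing mirrors of graph orbifolds}\label{sec:glue}

This section is devoted to the following result.

\begin{theorem}\label{thm:glue}
Let $N$ be a hypersurface in a closed right-angled $4$-orbifold $O$. If $O|N$ is a graph orbifold, then $O$ is a graph orbifold.
\end{theorem}

Let $W$ be the result of cutting $O$ along $N$. It has boundary $\partial W=N_+\sqcup N_-$, and $O$ is recovered by gluing with a diffeomorphism $\varphi\colon N_+\to N_-$. For a suborbifold $X\subseteq W$ transverse to $\partial W$, we denote by $\mir X$ the same space with $X\cap\partial W$ turned into a mirror. Thus $\mir W=O|N$. Folding along the new mirrors gives a retraction $\pi_1(\mir X)\to\pi_1(X)$, so $X$ is $\pi_1$-injective in $\mir X$.

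Fix a graph structure on $\mir W$. We regard its blocks $B$ and seams $S$ as subsets of $W$, keeping in mind that Definition \ref{def:graph} refers to $\mir B$ and $\mir S$. A \emph{face} of $B$ is a component of $B\cap\partial W$. A \emph{wall} is a component of the preimage of $\partial W$ in the universal cover of a component of $\mir W$. Each wall is fixed pointwise by a unique reflection. Since $N$ is embedded, \emph{distinct walls are disjoint}.

The proof has three parts. We first describe how a block can meet $\partial W$. We then modify the graph structure so that its faces give the reduced decomposition of $\partial W$. Finally, we glue.

\subsection{Vertical and horizontal blocks}

\begin{lemma}\label{lem:dichotomy}
Let $B$ be a block that has a face. Either all its faces are unions of fibers, and we call $B$ \emph{vertical}, or all its faces are transverse to the fibers, and we call $B$ \emph{horizontal}.

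In the second case there is an involution $\iota$ of $Y=B\cap\partial W$, possibly the identity, such that
\begin{equation}\label{eq:ibundle}
B\cong\bigl(Y\times[-1,1]\bigr)\big/\,(y,s)\sim(\iota y,-s),
\end{equation}
with $B\cap\partial W$ corresponding to $s=\pm1$. In particular, $\mir B$ has a horizontal $1$-fibration over $Y/\iota$.
\end{lemma}

\begin{proof}
The reflection in a wall preserves the lifted fibration. So at each point of a face, either its $(-1)$-eigenline is tangent to the fiber, or it fixes the tangent space of the fiber pointwise. The two conditions are closed and mutually exclusive, so one of them holds along the whole face. In the second case the face is a union of fibers. In the first case it submerses onto the base, so it meets every fiber. Distinct faces are disjoint, hence the two cases cannot occur in the same block.

Suppose that $B$ is horizontal. With its flat metric, a fiber in $B$ is compact and has nonempty totally geodesic boundary. Its universal cover is therefore a region of $\R^d$ between two parallel hyperplanes. Parametrize by $[-1,1]$ the segments that join these hyperplanes orthogonally, and let $\iota$ exchange their endpoints. This gives \eqref{eq:ibundle}.
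\end{proof}

\begin{lemma}\label{lem:essential}
The orbifold $O$ is aspherical, $N$ is essential, and the components of $W$ are $\pi_1$-injective in $O$.
\end{lemma}

\begin{proof}
Let $X$ be the universal cover of a component of $\mir W$. The closure of a component of the complement of the walls is a retract of $X$, by folding. It is thus contractible, and it is the universal cover of a component of $W$. Its boundary components are walls. So it is enough to show that walls are contractible: this says that $N_\pm$ are aspherical and $\pi_1$-injective in $W$.

Let $r$ be the reflection in a wall. By Smith theory, the fixed set of an involution on a contractible manifold is $\F_2$-acyclic. In particular $\operatorname{Fix}(r)$ is connected, so it equals the wall. Note also that an $\F_2$-acyclic manifold of dimension at most two is contractible.

The lifts of the blocks and seams make $X$ a tree of contractible manifolds, and those preserved by $r$ form a subtree. In an invariant lift of a seam, the fixed set is an $\F_2$-acyclic surface, so it is contractible. Consider an invariant lift of a block, which is an $\R^d$-bundle over a contractible manifold $\widetilde Q$ of dimension at most three. If the block is vertical, the fixed set is an $\R^d$-bundle over the fixed set of a reflection of $\widetilde Q$. If it is horizontal, the fixed set is an $\R^{d-1}$-bundle over $\widetilde Q$. In both cases it is contractible. Hence the wall is a tree of contractible spaces, and is contractible.
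\end{proof}

\subsection{Adapting the graph structure to the mirrors}

\begin{definition}\label{def:adapted}
A graph structure on $\mir W$ is \emph{adapted} if the following two conditions hold.
\begin{enumerate}[label=(\roman*)]
\item\label{it:types} Every block that has a face is of one of these types:
\begin{itemize}
\item a \emph{window}: a block of the form \eqref{eq:ibundle}, with $Y/\iota$ hyperbolic;
\item a \emph{circle block}: a vertical $1$-fibered block, each face of which is Seifert or closed;
\item a \emph{torus block}: a vertical $2$-fibered block.
\end{itemize}
\item\label{it:alt} Every seam that meets $\partial W$ is thin, and has a torus block on exactly one side.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:adapted}
The orbifold $\mir W$ has an adapted graph structure.
\end{lemma}

\begin{proof}
Blocks without faces play no role, and we ignore them whenever they appear.

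\paragraph{Step 1: vertical $1$-fibered blocks.} Geometrize them as in Remark \ref{rmk:refine}. Let $B$ be one of the resulting blocks, and let $Q$ be the base of $\mir B$. The faces of $B$ are $1$-fibered over mirrors of $Q$.

If $Q$ is hyperbolic, its mirrors are totally geodesic and of finite area. They have negative Euler characteristic, so $B$ is a circle block. It is also a circle block if all its faces are closed, and in particular if $Q$ is closed.

Otherwise $Q$ is $1$-fibered or thin, and some face has boundary. Suppose that $Q$ is thin. In the universal cover $\R^2$ of a fiber of $Q$, the walls trace a nonempty family of disjoint, hence parallel, lines of reflection. Their direction is rational and invariant under $\pi_1(Q)$, so it is a slope. Thus $Q$ is $1$-fibered in either case. By composition we give $\mir B$ a $2$-fibration. Now $B$ is a torus block or it is horizontal.

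\paragraph{Step 2: horizontal blocks.} Give each of them the $1$-fibration of Lemma \ref{lem:dichotomy}, and geometrize it. Each resulting block $B$ is of the form \eqref{eq:ibundle}, where $Q=Y/\iota$ is hyperbolic, $1$-fibered, thin, or closed and flat.

If $Q$ is hyperbolic, then $B$ is a window. The local groups of $Q$ are $2$-groups, because $Y$ is right-angled. So by Lemma \ref{lem:flat}, in the remaining cases $Q$ is Seifert, closed and $1$-fibered, or thin. Take a $1$-fibration of $Q$ in the first two cases and a $2$-fibration in the third. Lift it to an $\iota$-invariant fibration of $Y$, and use this on every level $Y\times\{s\}$. This gives a vertical fibration of $\mir B$. The faces of $B$ are finite covers of $Q$, so $B$ has become a circle block or a torus block. Condition \ref{it:types} now holds.

\paragraph{Step 3: seams.} Let $S$ be a seam that meets $\partial W$, and look at a block adjacent to it. If this is a window, $S$ is an interval bundle over a closed Euclidean $2$-orbifold. If it is a circle block, $S$ is $1$-fibered over a $2$-orbifold with nonempty boundary and $\chi=0$. If it is a torus block, $S$ is $2$-fibered. In all cases $S$ is thin.

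Replace $S$ by two parallel copies, and make the product region between them a torus block, using the $2$-fibration of $S$. Do this for every seam that meets $\partial W$. Each such seam now has a torus block on at least one side. If it has torus blocks on both sides, the two $2$-fibrations induced on it are isotopic by Theorem \ref{thm:3d}\ref{it:fib}. We match them in a collar and delete the seam. The merged block is again a torus block. After finitely many deletions, condition \ref{it:alt} holds.
\end{proof}

In an adapted structure, the faces with boundary are thin for torus blocks, Seifert for circle blocks and hyperbolic for windows. The boundary components of a face are $\pi_1$-injective in the seams that contain them, hence in $\mir W$, hence in $\partial W$. Therefore, for each of $N_+$ and $N_-$, exactly one of the following holds:
\begin{enumerate}[label=(\Alph*)]
\item\label{it:A} it is a single closed face of a vertical block, and its group is virtually solvable;
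\item\label{it:B} its faces form an alternating decomposition, with at least one thick piece.
\end{enumerate}
The two cases are distinguished by the fundamental group, so the same one occurs for $N_+$ and $N_-$.

In case \ref{it:B}, the two decompositions may be unrelated. For example, a Seifert piece of $N$ may be subdivided according to two different pants decompositions of its base. The next lemma removes these subdivisions by changing the blocks inside $W$.

\begin{lemma}\label{lem:reduced}
An adapted graph structure with the smallest number of thin faces has no redundant face.
\end{lemma}

\begin{proof}
Let $A$ be a redundant face. It belongs to a torus block $U$, with fibration $p\colon\mir U\to\Sigma$. Call \emph{marked} the mirrors of $\Sigma$ that lie below faces of $U$. They are pairwise disjoint. The marked mirror $a=p(A)$ is an arc with one or two endpoints on $\partial\Sigma$. Let $c$ be the union of $a$ and of the one or two components of $\partial\Sigma$ that meet $a$.

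Let $b$ be one of these components, and let $S$ be the seam above it. The faces adjacent to $A$ are Seifert, so the block on the other side of $S$ is a circle block. It induces a $1$-fibration of $\mir S$ for which $\partial S$ is a union of fibers. The fiber group of this $1$-fibration is normal in $\pi_1(\mir S)$ and lies in the fiber group of $p$. So it defines a slope over $b$. Since $A$ is redundant, these slopes extend to a common slope over $a$; the reflection in $A$ imposes no condition, because it acts trivially on the fibers. We obtain a slope over $c$, and hence over a regular neighbourhood of $c$.

Let $\Sigma_0$ be the union of this neighbourhood and of those complementary components that have finite fundamental group. Each such component is a quotient of a disc by a finite group. Its boundary is connected and carries its whole fundamental group, so the slope extends over $\Sigma_0$. The orbifold $\Sigma_0$ has infinite fundamental group, as it contains $b$, and so do the remaining complementary components. A connected $2$-orbifold with infinite fundamental group has $\pi_1$-injective boundary. Hence the components of the frontier of $\Sigma_0$ are essential in $\Sigma$.

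We now change the graph structure. Add as seams the preimages of the frontier components of $\Sigma_0$. They are essential, and their groups are virtually solvable. Give $p^{-1}(\Sigma_0)$ the $1$-fibration defined by the slope, which is vertical. On each seam $S$ above $c\cap\partial\Sigma$, the $1$-fibrations from the two sides now have commensurable fiber groups. By Theorem \ref{thm:3d}\ref{it:fib}, we can match them in a collar and delete $S$. This produces a vertical $1$-fibered block $B'$.

We claim that $B'$ is a circle block. In the regular neighbourhood of $c$, every marked arc has an endpoint on $c\cap\partial\Sigma$. A marked mirror in one of the added discs runs to the boundary of that disc, where it continues into the neighbourhood. So every face of $p^{-1}(\Sigma_0)$ reaches a deleted seam, and there it is glued to a Seifert face. Each face of $B'$ is therefore an unchanged face of an old circle block, or is $1$-fibered and contains a $\pi_1$-injective Seifert piece. In the second case it is Seifert. This proves the claim.

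What is left of $U$ consists of torus blocks. Each new seam has $B'$ on one side and one of these blocks on the other, and it is thin if it meets $\partial W$. So the new structure is adapted. The face $A$ has been absorbed into $B'$. Every other thin face has been left unchanged, shortened at its ends, or absorbed. Thus the number of thin faces has decreased, a contradiction.
\end{proof}

\subsection{Gluing the blocks}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
By Lemma \ref{lem:essential}, $O$ is aspherical. Choose an adapted graph structure on $\mir W$ without redundant faces.

In case \ref{it:A}, no seam meets $\partial W$, and every block that has a face is vertical. Adding $N$ to the seams gives a graph structure on $O$.

In case \ref{it:B}, the faces form reduced decompositions of $N_+$ and $N_-$. By Theorem \ref{thm:3d}\ref{it:jsj}, we can isotope $\varphi$ so that it sends faces to faces. This does not change the diffeomorphism type of $O$. Thin, Seifert and hyperbolic faces are distinguished by their groups. So $\varphi$ glues torus blocks to torus blocks, circle blocks to circle blocks, and windows to windows. The seams that meet $\partial W$ are glued into closed suborbifolds of $O$. We show that these, together with the other seams, define a graph structure.

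\paragraph{The new blocks are fibered.} On a pair of faces of torus blocks, or of circle blocks, that are identified by $\varphi$, the two fibrations are isotopic by Theorem \ref{thm:3d}\ref{it:fib}. We match them in a collar of the face. This does not interfere with the other blocks, since no compatibility across seams is required. So unions of torus blocks are $2$-fibered and unions of circle blocks are $1$-fibered. Their fibers are $\pi_1$-injective by Lemma \ref{lem:essential}.

Let $Z$ be a new block made of windows, and let $Y$ be the disjoint union of their faces. Give $Y$ the hyperbolic metric lifted from the bases of the windows, with all cusp sections of the same small area. The involutions in \eqref{eq:ibundle} combine into an isometry $\iota$ of $Y$. The gluing defines a second involution $\psi$ of $Y$, which exchanges the faces in $N_+$ with those in $N_-$. By Theorem \ref{thm:3d}\ref{it:hyp}, we can take $\psi$ to be an isometry without changing the diffeomorphism type of $Z$.

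The intervals of the windows now join to form a one-dimensional foliation of $Z$, tangent to $\partial Z$. The group generated by $\iota$ and $\psi$ is finite, so all leaves are closed and have finite holonomy. The universal cover of $Z$ is the product of the universal cover of a face with $\R$, and the leaves lift to the lines of this product. So the leaves are $\pi_1$-injective, and they form a $1$-fibration.

\paragraph{The new seams are essential.} Let $S^*\subset O$ be a connected union of thin seams. It is two-sided, because the torus blocks lie on exactly one side of it. It is either a cycle of product pieces, or a chain of product pieces with a twisted piece at each end. So $\pi_1(S^*)$ is an extension of $\Z$ or of the infinite dihedral group by a two-dimensional crystallographic group, and it is virtually solvable. The universal cover of $S^*$ is a bi-infinite chain of slabs, so $S^*$ is aspherical.

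It remains to prove $\pi_1$-injectivity. Let $S$ be one of the thin seams in $S^*$. Since $\mir S$ is $\pi_1$-injective in $\mir W$, the slab $\widetilde S$ embeds in the universal cover of the corresponding component of $W$. The reflections in the two boundary planes of $\widetilde S$ are distinct in $\pi_1(\mir S)$, hence in $\pi_1(\mir W)$. So these two planes lie in \emph{distinct} walls.

It follows that the chain of slabs covering $S^*$ traces a path without backtracking in the Bass--Serre tree of the splitting of $\pi_1(O)$ along $N$. In particular, different slabs go to different vertices. An element of the kernel of $\pi_1(S^*)\to\pi_1(O)$ must then preserve each slab, so it lies in $\pi_1(S)$. But $\pi_1(S)$ injects into $\pi_1(O)$ by Lemma \ref{lem:essential}, so the element is trivial.

The seams that are disjoint from $\partial W$ remain essential by the same lemma. This completes the proof.
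\end{proof}

\section{Haken manifolds with zero Euler characteristic}\label{sec:main}

The gluing theorem also takes care of the pieces at the end of a hierarchy.

\begin{proposition}\label{prop:cells}
If $T$ is a flag triangulation of $S^3$ with $\gamma_2(T)=0$, then $P_T$ is a graph orbifold.
\end{proposition}

\begin{proof}
We argue by induction on the number of collapses in Theorem \ref{thm:spheres}\ref{it:choi}. Let $J$ be the interval with two mirrors. If $T$ is octahedral, then $P_T=J^4$ is a single block.

Suppose that the flag sphere $T'$ is obtained from $T$ by collapsing an edge $\{x,y\}$ whose link is a square $C$, and that $P_{T'}$ is a graph orbifold. Let $L$ be the link in $T'$ of the merged vertex. It is a flag $2$-sphere that contains $C$ as a full subcomplex.

The mirrors of $P_T$ that correspond to $x$ and $y$ meet along a copy of the Euclidean orbifold $E=P_C=J^2$. Push their union into $P_T$ and smooth the corner. We get a hypersurface $N\cong P_L$, which is divided by a copy of $E$ into two parts $N_x$ and $N_y$. This copy of $E$ is essential in $N$, since a full subcomplex generates its own Coxeter group.

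The orbifold $P_T|N$ has two components. One is $P_{T'}$. The other, which we call $R$, is $N\times[0,1]$ with the following mirrors at its ends: one along $N\times\{0\}$, and two along $N\times\{1\}$ that meet at a right angle along $E\times\{1\}$.

Take a parallel copy of $E$ on each side of $E$ in $N$, and cut $R$ along the products of these copies with $[0,1]$. The pieces are
\[
N_x\times J,\qquad E\times\Pi,\qquad N_y\times J,
\]
where $\Pi$ is a pentagon with two nonadjacent boundary sides and three mirrors. The two boundary components of $\Pi$ are copies of $J$, and their infinite dihedral groups inject into $\pi_1(\Pi)=\Z/2*(\Z/2)^2$. So the three pieces are aspherical, with $\pi_1$-injective boundary components $E\times J$. The first and the last are $1$-fibered and the middle one is $2$-fibered. Hence $R$ is a graph orbifold, and so is $P_T$ by Theorem \ref{thm:glue}.
\end{proof}

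\begin{theorem}\label{thm:main}
A Haken $4$-orbifold $O$ has $\chi(O)=0$ if and only if it is a graph orbifold.
\end{theorem}

\begin{proof}
We have already noted that graph orbifolds have $\chi=0$. Conversely, let $O_0,\dots,O_m$ be as in Definition \ref{def:haken}, and let $P_{T_1},\dots,P_{T_k}$ be the components of $O_m$. By \eqref{eq:chi},
\[
16\,\chi(O)=\gamma_2(T_1)+\dots+\gamma_2(T_k).
\]
If $\chi(O)=0$, every summand vanishes by Theorem \ref{thm:spheres}\ref{it:do}. So $O_m$ is a graph orbifold by Proposition \ref{prop:cells}. By Theorem \ref{thm:glue}, the same holds for $O_{m-1},\dots,O_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sv}]
Choose a graph structure on $M$. Collapse each seam to a point, and each fiber in the interior of a block to a point. The quotient $K$ is a finite polyhedron of dimension at most three, made from the underlying spaces of the bases by coning off their boundary components and identifying cone points in pairs.

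Every point of $K$ has a neighbourhood whose preimage is a tubular neighbourhood of a fiber or of a seam. Such a preimage has virtually solvable fundamental group. Refine this cover of $K$ to one of multiplicity at most four, and take the components of the preimages of its members. Gromov's vanishing theorem gives $\SV{M}=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hopf}]
We have $\chi(M)\ge 0$, so it is enough to find $\Z^2$ in the group of any graph manifold. Such a subgroup exists in the group of a seam and in the fiber group of a $2$-fibration. The only other possibility is that $M$ is $1$-fibered over a closed aspherical $3$-orbifold. By geometrization, the group of the base has an element of infinite order. The square of a lift of it commutes with the fiber, and together they generate $\Z^2$.
\end{proof}

\begin{remark}
Both corollaries extend at once to manifolds that are finitely covered by a Haken manifold. They also extend to the \emph{generalized} Haken $4$-manifolds of \cite{DE}, whose hierarchies end with contractible manifolds dual to flag homology spheres. Indeed, both parts of Theorem \ref{thm:spheres} hold for flag homology spheres \cite[Theorems 1.2 and 1.3]{Choi}. So when $\chi=0$, each final piece is bounded by $S^3$, and it is homeomorphic to a ball by Freedman's theorem \cite{FQ}. The manifold is then homeomorphic to a Haken one.
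\end{remark}

\section{Rigidity}\label{sec:rigid}

Theorem \ref{thm:rigid_intro} follows from Theorem \ref{thm:main} and the next result. The proof follows the scheme used by Waldhausen in dimension three, and by Frigerio, Lafont and Sisto \cite{FLS} for their class of high-dimensional graph manifolds.

\begin{theorem}\label{thm:rigid}
Let $M$ and $M'$ be connected graph $4$-manifolds whose fundamental groups are not virtually solvable. Every isomorphism $\pi_1(M)\to\pi_1(M')$ is induced by a diffeomorphism.
\end{theorem}

\begin{proof}
\emph{Step 1: a normal form.} Geometrize the $1$-fibered blocks of $M$, and regard as $2$-fibered those whose base is $1$-fibered. A block with flat base has virtually solvable group, so it is not all of $M$. It then has boundary, and it is an interval bundle over a closed $3$-manifold. Absorb the product bundles into their neighbours. Each piece is now of one of three types:
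\begin{itemize}
\item[(H)] $1$-fibered over a hyperbolic $3$-orbifold;
\item[(S)] $2$-fibered over a $2$-orbifold with $\chi<0$;
\item[(I)] a twisted interval bundle.
\end{itemize}
Among decompositions with these types of pieces, choose one with the fewest seams. No seam has type (I) on both sides, since $\pi_1(M)$ is not virtually solvable.

If a seam has type (S) on both sides, the two fiber groups are not commensurable. Otherwise they would be equal, because each is normal in the group of the seam with infinite cyclic or infinite dihedral quotient. The two fibrations of the seam would then be isotopic \cite{Wal}, and we could delete it.

Similarly, if a seam separates pieces of types (S) and (I), the fiber group is not normal in the group of the piece of type (I). Otherwise the core of that piece would have a $2$-fibration with commensurable fiber group, by Stallings' fibration theorem and its dihedral version \cite[Chapter 11]{Hem}. We could extend this fibration over the piece and again delete the seam.

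Decompose $M'$ in the same way. Use the given isomorphism to regard the two Bass--Serre trees $\mathcal T$ and $\mathcal T'$ as trees for one group.

\smallskip
\emph{Step 2: the trees agree.} Call a vertex \emph{large} if it has type (H) or (S). At a large vertex, the stabilizers of two distinct edges intersect in a finite extension of the fiber group.

Let $G$ be the stabilizer of a large vertex of $\mathcal T$, and let $A$ be its fiber group. Suppose that $G$ fixes no vertex of $\mathcal T'$. Since $G$ contains a nonabelian free group and edge stabilizers are virtually solvable, $G$ preserves no line and no end. So its finitely generated virtually abelian normal subgroup $A$ fixes pointwise the minimal $G$-invariant subtree.

In type (H), it follows that the lattice $G/A$ in $\operatorname{Isom}(\mathbb H^3)$ splits over a virtually solvable subgroup, which is impossible. In type (S), the group $A$ has rank two and fixes a line in $\mathcal T'$. This line has no vertex of type (H), and at each of its vertices of type (S) the fiber group is commensurable with $A$. Two consecutive such vertices are adjacent, or are joined through a vertex of type (I). Either case contradicts Step 1.

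So $G$ fixes a vertex of $\mathcal T'$. This vertex is unique and large, because $G$ is not virtually solvable. By symmetry, we obtain an equivariant bijection between the large vertices of the two trees. Two distinct large vertices have a common stabilizer of Hirsch length three exactly when they are adjacent or are joined through a vertex of type (I). The second case occurs exactly when, in addition, some element exchanges them. Hence the bijection extends to an equivariant isomorphism $\mathcal T\to\mathcal T'$.

\smallskip
\emph{Step 3: the pieces.} We now have isomorphisms between the groups of corresponding pieces, respecting the boundary subgroups. For type (I), they are induced by diffeomorphisms, by the rigidity of closed geometric aspherical $3$-manifolds applied to the cores.

For a large piece, the fiber group is the maximal normal virtually solvable subgroup, so it is preserved. The induced isomorphism between the groups of the bases is realized by a diffeomorphism, by Mostow--Prasad rigidity or by the Dehn--Nielsen theorem for $2$-orbifolds. The flat metrics on the fibers reduce the structure groups to affine groups. So the uniqueness theorem for the smooth Seifert construction with fiber modelled on $\R^d$ \cite[Chapter 7]{LR} applies. It lifts the diffeomorphism of the bases to a diffeomorphism of the pieces that induces the given isomorphism.

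\smallskip
\emph{Step 4: the seams.} Insert a collar at each seam. Lift the diffeomorphisms of Step 3 equivariantly to the universal covers. The lifted collars are contractible, so we can extend equivariantly over them, sending each collar to the corresponding one. The resulting map $M\to M'$ induces the given isomorphism, and on each collar it determines a homotopy between two diffeomorphisms $S\to S'$.

Here $S$ is a closed orientable flat, Nil or Sol manifold. For these, homotopic diffeomorphisms are isotopic \cite{Wal,Sco,BO}, and every central element of $\pi_1(S)$ is the trace of a circle action. Since $S$ is aspherical, the homotopy can therefore be deformed, relative to its ends, to an isotopy. Using these isotopies on the collars gives the required diffeomorphism.
\end{proof}

\section{Other questions}\label{sec:questions}

Theorem \ref{thm:main_intro} suggests a stronger form of Question \ref{q:main}.

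\begin{question}
Is every closed aspherical $4$-manifold with $\chi=0$ homotopy equivalent to a graph manifold?
\end{question}

Such a manifold has positive first Betti number, since $\chi=2-2b_1+b_2$. In dimension three this would be enough to start a hierarchy, but we know no substitute for the loop theorem in dimension four. A first case to examine is that of nonpositively curved cubical manifolds whose hyperplanes are not embedded in any finite cover.

Our method only treats the extremal case, so it is natural to ask for a quantitative version of Corollary \ref{cor:sv}.

\begin{question}
Is there a constant $C$ such that $\SV{M}\le C\chi(M)$ for every closed Haken $4$-manifold $M$? Does this hold at least for the manifolds $M(T)$?
\end{question}

\end{document}
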